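\documentclass[letterpaper, 11pt, reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ta}{\theta}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\dx}{\partial_x}
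\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Com}{Com}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[White noise for ILW on the real line]{Invariance of white noise for the intermediate long wave equation on the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q35, 35Q53, 37K10, 60H30}
\keywords{intermediate long wave equation; white noise; invariant measure; infinite volume; renormalization}

\begin{abstract}
We construct the dynamics of the intermediate long wave equation (ILW) on the real line with white noise initial data, at every finite depth, and prove that white noise is invariant. White noise does not decay and lies in the range where ILW is ill-posed. Both the equation and its Lax operator need a logarithmic renormalization. We obtain the flow as a limit of commuting flows. The main new point is that these flows can be solved in closed form: each of them conjugates an exponential of the position operator by a function of the initial Lax operator. No estimate on the difference of two solutions is needed, which is how we avoid the quasilinear instability of ILW on the line.
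\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The intermediate long wave equation (ILW)
\begin{align}
\dt u-\G_\dl\dx^2u=\dx(u^2),\qquad (t,x)\in\R\times\R,
\label{ILW}
\end{align}
describes internal waves in a stratified fluid of depth $0<\dl<\infty$. Here, $\G_\dl$ is the Fourier multiplier with symbol $-i(\coth(\dl\xi)-(\dl\xi)^{-1})$. The equation is completely integrable. It tends to the Benjamin-Ono equation (BO) as $\dl\to\infty$ and, after rescaling, to the Korteweg-de Vries equation (KdV) as $\dl\to0$; see \cite{KS}. Since \eqref{ILW} is Hamiltonian and conserves $\int u^2dx$, it formally preserves white noise. Our goal is to construct this dynamics in infinite volume.

At depth zero the answer is known. KdV preserves white noise on the circle \cite{QV,Oh}, and Killip, Murphy, and Vi\c{s}an \cite{KMV} proved the same on the line. They obtained a measure-preserving group as a limit of commuting flows. As white noise cannot be squared, they expressed the equation through a local conservation law attached to the Lax operator. See \cite{FKV,BS} for later work on other equations in infinite volume.

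Much less is known at positive depth. ILW is globally well-posed in $L^2(\R)$ \cite{IS,CLOP} and in $H^s(\T)$ for $s>-\frac12$ \cite{GL}. It obeys a priori bounds for $s>-\frac12$ \cite{HKV} and is ill-posed for $s<-\frac12$ \cite{CFLOP}. The measures studied in \cite{LOZ,CLO} live on the circle and are smoother than white noise, while the scattering theory in \cite{PW,KVW} concerns decaying potentials. Although ILW converges to KdV in $L^2$ \cite{CLOZ}, the two equations are of a different nature. Chapouto, Harrop-Griffiths, Li, and Oh \cite{CHLO} showed that on the line only the frequencies $|\xi|\le\dl^{-1}$ behave like KdV. The residual dynamics has a `low $\times$ high $\mapsto$ high' instability and its solution map is not $C^2$. White noise does not decay, is not locally in $H^{-\frac12}$, and fully occupies the frequencies of this residual part.

\medskip

The map $u\mapsto2\dl\,u(4\dl^2t,2\dl x)$ changes the depth to $\frac12$ and only alters the variance of white noise. We therefore fix $\dl=\frac12$ and let $\zeta$ be a white noise on $\R$ of arbitrary variance $\sigma^2>0$, with law $\mu$. Set
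\[
D=-i\dx,\qquad \Ld=e^{-D},\qquad H=D+\Ld-1,
\]
and let $X$ denote multiplication by $x$. Note that $\Ld^\eta f=f(\,\cdot+i\eta)$. By \cite{GK,HKV}, a smooth function $u$ solves \eqref{ILW} if and only if $\dt L=i[Q,L]$, where
\begin{align}
L=H+u,\qquad Q=D^2+2D(\Ld-1)+Du+uD+\big(i\coth(\tfrac D2)\dx u\big).
\label{Lax}
\end{align}
The operator $Q$ makes no sense for white noise, but the local conservation law for the equation $\dt f=iQf$ does. Let
\[
F_a(x)=\big(1+e^{2\pi(x-a)}\big)^{-1},\quad a\in\R,\qquad F=F_0.
\]
By Lemma \ref{LEM:comm}, this law reads $\frac d{dt}\int F_a|f|^2dx=\J_a(L;f)$, where
\begin{align}
\J_a(L;f)=-2\Re\jb{Lf,F_a'f}-2\Im\big(\overline{f(a+\tfrac i2)}\,f'(a+\tfrac i2)\big).
\label{J}
\end{align}
The potential enters \eqref{J} only through $L$. This is the form of the equation that we use, in the spirit of \cite{KMV}.

Let $\PP_N$ be the projector onto frequencies $|\xi|\le N$. With $\ell=\log N$, let $\zeta_N$ be the result of applying $\PP_N$ to the $\ell$-periodic extension of $\zeta|_{[-\ell/2,\ell/2]}$. The operators $H+\zeta_N$ have no limit, and we must add a constant $c_N=\frac{\sigma^2}{2\pi}\log N+O(1)$, specified in Subsection \ref{SUB:noise}. Since $u+c$ solves \eqref{ILW} exactly when $u$ solves it with the extra drift $2c\,\dx u$, we are studying the renormalized equation
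\begin{align}
\dt u-\G_\dl\dx^2u=\dx(u^2)+2\cdot\infty\cdot\dx u.
\label{rILW}
\end{align}
Lastly, for $n\ge2$, set $\beta_n=2\log n-\frac23\log2$ and
\begin{align}
\varphi_n(\ld)=\frac{4n^4\ld}{(\ld^2+n^2)(\ld^2+4n^2)},\qquad
w_n(\ld)=-2\pi\varphi_n(\ld)+\beta_n(i\ld-\pi).
\label{wn}
\end{align}

We now state the main result.

\begin{theorem}\label{THM:1}
\textup{(i)} There are a Borel set $\Sigma$ with $\mu(\Sigma)=1$ and self-adjoint operators $L_u$, $u\in\Sigma$, on $L^2(\R)$ such that $H+\zeta_N+c_N\to L_\zeta$ in the strong resolvent sense, in probability. Functions in $\dom L_u$ extend holomorphically to $0<\Im x<1$. The unitary equivalence class of the pair $(L_u,X)$ determines $u\in\Sigma$.

\medskip\noindent
\textup{(ii)} There are Borel maps $\Phi_t$, $t\in\R$, which preserve $\mu$ and satisfy $\Phi_0=\mathrm{Id}$ and $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ almost everywhere. The process $u(t)=\Phi_t(\zeta)$ is continuous in probability in $H^s_{\rm loc}(\R)$, $s<-\frac12$, and solves \eqref{rILW} in the following sense. There is a measurable family of random unitary operators $U(t)$ such that, for all $t,a\in\R$, we almost surely have $L_{u(t)}=U(t)L_\zeta U(t)^*$ and
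\begin{align}
\int F_a|U(t)f|^2dx=\int F_a|f|^2dx+\int_0^t\J_a\big(L_{u(\tau)};U(\tau)f\big)d\tau
\label{sol}
\end{align}
for all $f\in\dom L_\zeta$.

\medskip\noindent
\textup{(iii)} In the strong resolvent sense, in probability, we have
\begin{align}
U(t)^*e^{2\pi X}U(t)=\lim_{n\to\infty}e^{tw_n(L_\zeta)}\,e^{2\pi X}\,\big(e^{tw_n(L_\zeta)}\big)^*.
\label{formula}
\end{align}
By \textup{(i)}, this formula determines $u(t)$ from the initial Lax operator.

\medskip\noindent
\textup{(iv)} Let $u_{n,N}$ solve the finite-dimensional Hamiltonian system
\begin{align}
\dt u=-4\pi\PP_N\dx\big(\varphi_n(H+u+c_N)(x,x)\big)+\beta_n\dx u,\qquad u|_{t=0}=\zeta_N.
\label{Gal0}
\end{align}
Then $u(t)=\lim_{n\to\infty}\lim_{N\to\infty}u_{n,N}(t)$ in $H^s_{\rm loc}(\R)$, $s<-\frac12$, in probability.
\end{theorem}

To our knowledge, this is the first construction of an invariant measure for ILW in infinite volume. Without the projector, the vector field in \eqref{Gal0} converges to that of ILW on smooth functions; see Lemma \ref{LEM:cons}.

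The plan of approximating by commuting flows is due to Killip and Vi\c{s}an \cite{KV}, and the order of the limits in (iv) is that of \cite{KMV}. In \cite{KMV}, the commuting flows are constructed in infinite volume through difference estimates and a multiscale analysis. For ILW these flows have no smoothing effect, and the Lax operator is not a continuous function of the potential. Our main observation is that they can instead be solved explicitly. The flow $\dt u=-4\pi\dx(\varphi(L)(x,x))$ has a Lax propagator $U(t)$ with
\begin{align}
U(t)^*e^{2\pi X}U(t)=e^{-2\pi t\varphi(L(0))}\,e^{2\pi X}\,e^{-2\pi t\varphi(L(0))}.
\label{proj}
\end{align}
The right-hand side makes sense for any self-adjoint $L(0)$ and is continuous under strong resolvent convergence. Uniqueness, commutativity, and the infinite volume limit of these flows then follow from the rigidity statement in (i).

Identity \eqref{proj} is a continuum version of the projection method for the hyperbolic Calogero-Sutherland system \cite{OP,KKS}. It is also related to the QR solution of the Toda lattice \cite{Symes} and to G\'erard's formula for BO \cite{Ge}. The construction of $L_\zeta$ adapts paracontrolled calculus \cite{GIP}, as used for the Anderson Hamiltonian in \cite{AC,GUZ}.

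In Section \ref{SEC:op} we prove (i). In Section \ref{SEC:flow} we construct the commuting flows and show that they preserve $\mu$. We take the limit $n\to\infty$ in Section \ref{SEC:lim}.

\begin{remark}
The renormalization is produced by the residual part of \cite{CHLO}. For the scaled ILW studied there, with white noise of unit variance cut off at frequency $N\gg\dl^{-1}$, the leading term of the drift in \eqref{rILW} is $\frac\dl{3\pi}\log(\dl N)$. It comes from the frequencies above $\dl^{-1}$ and has no counterpart for KdV.
\end{remark}

\begin{remark}
As in \cite{KMV}, our solution is singled out as the limit of the commuting flows. We do not prove that it is the only process satisfying \eqref{sol}, or that classical solutions with mollified data converge to it. Continuity in time is proved in probability, not almost surely. Our estimates are not uniform in $\dl$, so we do not treat the shallow-water limit of $\Phi_t$.
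\end{remark}

\section{Preliminaries}

\subsection{Notations}
We write $A\les B$ if $A\le CB$, and $\jb x=(1+x^2)^{1/2}$. The inner product $\jb{f,g}=\int\bar fg\,dx$ is linear in $g$, and $\|\cdot\|$ is the $L^2$-norm or the operator norm. The space $\D=\{f:\widehat f\in C_c^\infty\}$ is a core for $H$. We write $p(\xi)=\xi+e^{-\xi}-1$ for the symbol of $H$ and $R(z)=(L-z)^{-1}$. The unitary group $\U$ of $L^2(\R)$ carries the strong topology, in which it is a Polish space.

Let $\Pi$ be a Fourier multiplier with a smooth real symbol, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $\eta>0$, the operators $\Ld^\eta\Pi$ and $\Ld^{-\eta}(1-\Pi)$ are convolutions with Schwartz functions. We fix $\eps=\frac1{200}$.

\subsection{On paraproducts}
Let $\Delta_j$, $j\ge-1$, be the Littlewood-Paley blocks of \cite{BCD} and $S_j=\sum_{k\le j}\Delta_k$. Set
\[
f\prec g=\sum_jS_{j-2}f\,\Delta_jg,\qquad f\circ g=\sum_{|j-k|\le1}\Delta_jf\,\Delta_kg.
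\]
A weight is a positive function with $\om(x)\le C\jb{x-y}^k\om(y)$. Constants depend on $\om$ only through $C$ and $k$. The norms of $L^2(\om)$, $H^s(\om)$, and $\C^s(\om)$ are
\[
\|\om f\|,\qquad\big\|2^{js}\|\om\Delta_jf\|\big\|_{\ell^2_j},\qquad\sup_j2^{js}\|\om\Delta_jf\|_{L^\infty}.
\]
The multiplier $\Pi$ is bounded on $H^s(\om)$ and $\C^s(\om)$, and $H^s(\om)\subset\C^{s-\frac12}(\om)$.

We use the following standard estimates; see \cite{BCD,GIP,GUZ}, and \cite{MP} for weights. The weights multiply, and $s-$ denotes any index smaller than $s$. Let $f\in H^{s_1}$, $g\in\C^{s_2}$, and $h\in\C^{s_3}$.
\begin{itemize}
\item[(P1)] $f\prec g\in H^{(\min(s_1,0)+s_2)-}$ and $g\prec f\in H^{(s_1+\min(s_2,0))-}$.
\item[(P2)] $f\circ g\in H^{(s_1+s_2)-}$ if $s_1+s_2>0$, or if $\widehat f$ and $\widehat g$ are supported in the same half-line $\pm[1,\infty)$.
\item[(P3)] $\Com(f,g,h):=(f\prec g)\circ h-f(g\circ h)\in H^{(s_1+s_2+s_3)-}$ if $0<s_1<1$ and $s_2+s_3<0<s_1+s_2+s_3$.
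\item[(P4)] $\int k\,(f\prec g)-\int f\,(k\circ g)$ is a bounded trilinear form in $k,f\in H^{s_1}$ and $g$, if $s_1>0$ and $2s_1+s_2>0$.
\item[(P5)] If $f\in\C^{s_1}$ with $0<s_1<1$, then $\Delta_j(f\prec g)-f\Delta_jg=O(2^{-j(s_1+s_2)})$ in $L^\infty$.
\end{itemize}
The estimates (P1) and (P2) also hold with $\C$ in place of $H$.

\subsection{Two commutator identities}

\begin{lemma}\label{LEM:comm}
Let $u$ be real and bounded, and $L=H+u$. For $f,g\in\dom H$, we have
\begin{align}
i\big(\jb{Lg,F_af}-\jb{g,F_aLf}\big)=\jb{g,F_a'f}+\overline{g(a+\tfrac i2)}\,f(a+\tfrac i2).
\label{comm}
\end{align}
If $u$ is smooth and $f\in\D$, then $\jb{f,i[F_a,Q]f}=\J_a(L;f)$.
\end{lemma}

\begin{proof}
We may take $a=0$ and $f,g\in\D$. The function $F$ is $i$-periodic. Its only pole in $0<\Im x<1$ is $\frac i2$, with residue $-\frac1{2\pi}$. Hence
\begin{align}
i\int F(x)\big(k(x)-k(x+i)\big)dx=k(\tfrac i2)
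\label{res}
\end{align}
for entire $k$ decaying rapidly in the strip. With $k(x)=\overline{g(\bar x+i)}f(x)$, the left-hand side is $\jb{g,i[\Ld,F]f}$. Since $i[D,F]=F'$, we obtain \eqref{comm}.

Now take $g=f$, and let $k_1(x)=\overline{Df(\bar x+i)}f(x)$ and $k_2(x)=\overline{f(\bar x+i)}Df(x)$. Then $k_1-k_2=ik'$. Applying \eqref{res} to $\frac12(k_1+k_2)$ gives
\[
\jb{f,i[D\Ld,F]f}=i\int F(x)\big(k_1(x)-k_2(x+i)\big)dx=\Im\big(\overline{f(\tfrac i2)}f'(\tfrac i2)\big)+\Re\jb{\Ld f,F'f}.
\]
The other terms of $Q$ contribute $2\Re\jb{(D-1+u)f,F'f}$ to $\jb{f,i[Q,F]f}$.
\end{proof}

\subsection{The enhanced noise}\label{SUB:noise}
Given $u$, set $\ta=\ta_u=D^{-1}\Pi u$. By \emph{smooth data} we mean a pair
\[
\Xi(u,c)=(u,Z),\qquad Z=\ta\circ u-c,
\]
where $u$ is a real trigonometric polynomial and $c\in\R$. Its Lax operator is $L_\Xi=H+u+c$. Let $\X$ be the closure of the smooth data in
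\[
\C^{-\frac12-\eps}(\jb x^{-\eps})\times\C^{-\eps}(\jb x^{-\eps}).
\]
This is a Polish space. Throughout, we write $A=2+\|\Xi\|$.

Set $c_N=\E[\ta_{\zeta_N}\zeta_N]$ and $\tilde c_J=\E[\ta_\zeta\,S_J\zeta]$. Let $\Sigma$ be the set of real $u$ for which
\begin{align}
Z=\lim_{J\to\infty}(\ta\circ S_Ju-\tilde c_J)
\label{Z}
\end{align}
exists in $\C^{-\eps}(\jb x^{-\eps})$ and $\Xi(u):=(u,Z)$ belongs to $\X$. It is a translation invariant Borel set.

\begin{lemma}\label{LEM:noise}
We have $\mu(\Sigma)=1$, and $\E\|\Xi(\zeta_N,c_N)-\Xi(\zeta)\|^q\to0$ for every $q<\infty$.
\end{lemma}

\begin{proof}
Let $u$ be $\zeta$ or $\zeta_N$, and let $Z_j$ be the centered part of $\sum_{|k-j|\le1}\Delta_j\ta\,\Delta_ku$. Wick's formula gives
\[
\E|\Delta_ju(x)|^2\les2^j,\qquad\E|\Delta_mZ_j(x)|^2\les2^{m-j},
\]
uniformly in $N$ and $x$. Moreover, $\Delta_mZ_j=0$ for $m>j+5$. The same holds with $\Delta_kS_Ju$ in place of $\Delta_ku$. By hypercontractivity and Bernstein's inequality, the norms of $\Delta_ju$ and $Z_j$ in the two spaces defining $\X$ are $O(2^{-j\eps/2})$ in every moment. This gives almost sure convergence in \eqref{Z}, with limit $\sum_jZ_j$. For fixed $j$ and $x$, we have $\Delta_j\zeta_N(x)\to\Delta_j\zeta(x)$ in mean square, and likewise for $\ta$. The uniform bounds then give convergence of each block, and of the sums, in the weighted norms.
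\end{proof}

\section{The Lax operator with white noise potential}\label{SEC:op}

\subsection{Regularity}
Let $\Xi$ be smooth data and $L=L_\Xi$. Given $f$, set
\[
f^\sharp=f+f\prec\ta,\qquad[f]_\om=\|f\|_{H^{2/5}(\om)}+\|f^\sharp\|_{H^{3/5}(\om)}.
\]
Expanding the product, we have
\begin{align}
(u+c)f=f\prec u+u\prec f+u\circ f^\sharp-\Com(f,\ta,u)-fZ.
\label{prod}
\end{align}
Let $\NN(f)=(u+c)f-D(f\prec\ta)$, so that
\begin{align}
Lf=Df^\sharp+(\Ld-1)f+\NN(f).
\label{Lf}
\end{align}
To get $\NN(f)$, replace $f\prec u$ in \eqref{prod} by $f\prec(1-\Pi)u-Df\prec\ta$. Only finitely many blocks contribute to $\Pi(f\prec(1-\Pi)u)$ and to $(1-\Pi)(f\prec\ta)$. Hence (P1)--(P3) give
\begin{align}
\|(u+c)f\|_{H^{-1}(\om)}+\|\NN(f)\|_{H^{-1}(\om)}+\|\Pi\NN(f)\|_{H^{-1/9}(\om)}\les A^2[f]_{\om\jb x^{2\eps}}.
\label{Nest}
\end{align}
For $0<\eta<1$, define
\[
\|h\|_{\eta,\om}=\|\Pi h\|_{H^{-1/8}(\om)}+\|\Ld^{-\eta}(1-\Pi)h\|_{L^2(\om)}.
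\]
This is $\les\|h\|_{L^2(\om)}$, but it also allows $\widehat h$ to grow exponentially as $\xi\to-\infty$.

\begin{lemma}\label{LEM:reg}
Let $\Xi$ be smooth data and $f\in H^1(\R)$. Let $0<\eta'<1-\eta$, and set $\om_+=\om\jb x^{1/10}$ and $\mathcal M=\|Lf\|_{\eta,\om}+\|f\|_{L^2(\om_+)}$. Then
\begin{align}
[f]_\om+\|f^\sharp\|_{H^{7/8}(\om)}+\|f\|_{\C^{3/8}(\om)}+\|\Ld^{\eta'}f\|_{H^2(\om)}&\les A^C\mathcal M,\label{reg1}\\
[f]_\om&\les A^C\mathcal M^{\frac{24}{35}}\|f\|_{L^2(\om_+)}^{\frac{11}{35}}.\label{reg2}
\end{align}
If $u$ is $\ell$-periodic with $\ell\ge1$, the same holds with $\om=\om_+=1$ and with $A\ell$ in place of $A$.
\end{lemma}

\begin{proof}
By truncating $\om$, we may assume that it is bounded, so that the left-hand side of \eqref{reg1} is finite once $\mathcal M$ is, by the identities below. Let $h=Lf$ and $\om'=\om\jb x^{2\eps}$. For $0\le\eta'<1-\eta$, we have
\[
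\Ld^{\eta'}(1-\Pi)f=\Ld^{\eta'-1}(1-\Pi)\big(h-Df+f-(u+c)f\big).
\]
We use this for the negative frequencies, and $\Pi$ applied to \eqref{Lf} for the positive ones. With \eqref{Nest}, we get
\begin{align}
\|f^\sharp\|_{H^{7/8}(\om)}+\|\Ld^{\eta'}f\|_{H^2(\om)}\les\|h\|_{\eta,\om}+A^2[f]_{\om'}
\label{reg3}
\end{align}
for $\eta'>0$. By (P1), we have $\|f\prec\ta\|_{H^{2/5}(\tilde\om)}\les A\|f\|_{L^2(\tilde\om\jb x^\eps)}$ for any weight $\tilde\om$. Interpolating $f^\sharp$ between $H^{7/8}(\om)$ and $L^2(\om\jb x^{7\eps})$, we obtain
\[
[f]_{\om'}\les A\|f^\sharp\|_{H^{7/8}(\om)}^{\frac{24}{35}}\|f\|_{L^2(\om_+)}^{\frac{11}{35}}+A\|f\|_{L^2(\om_+)}.
\]
Together with \eqref{reg3} and Young's inequality, this gives \eqref{reg2} and all of \eqref{reg1} except the H\"older bound. For the latter, $f^\sharp\in H^{7/8}\subset\C^{3/8}$. Also $f\in\C^{-1/10}$, so $f\prec\ta\in\C^{3/8}$ by (P1). In the periodic case, the unweighted norm of $\Xi$ is $\les A\ell$, and no weights are needed.
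\end{proof}

\subsection{Construction}

\begin{proposition}\label{PROP:op}
The map $\Xi\mapsto L_\Xi$ extends to $\X$, with values in the self-adjoint operators, and is continuous for strong resolvent convergence. For $f\in\dom L_\Xi$, the identity \eqref{comm} holds, and so does \eqref{reg1} with $\om=\jb x^{-1}$, $\mathcal M=\|(L_\Xi+i)f\|$, and any $0<\eta'<1$. If $u\in\Sigma$ and $L_u:=L_{\Xi(u)}$, then
\begin{align}
L_uf=Hf+\lim_{J\to\infty}(S_Ju+\tilde c_J)f
\label{Lu}
\end{align}
in the sense of distributions.
\end{proposition}

In particular, functions in $\dom L_\Xi$ are continuous on $0\le\Im x<1$ and holomorphic inside. They grow at most polynomially on closed substrips. The values $(R_\Xi(z)h)(x)$ depend continuously on $(\Xi,h)\in\X\times L^2$, locally uniformly in the strip.

\begin{proof}
Fix $z\notin\R$. In the first two steps the data are smooth.

\smallskip\noindent
$\bullet$ {\bf Step 1: decay.} Let $f=R(z)h$ and $\om=\min(r+|x|,r')$, where $1\le r<r'$. The function
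\[
\om^2*(-F')=(r')^2-\int(\om^2)'(a)F_a\,da
\]
is comparable to $\om^2$. Its derivative and that of $\om^2$ are $O(\tilde\om^2)$, where $\tilde\om=\om(r+|x|)^{-1/2}$. Integrating \eqref{comm} with $g=f$ against $(\om^2)'(a)\,da$ gives
\[
|\Im z|\,\|\om f\|^2\les\|\om f\|\|\om h\|+\|\tilde\om f\|^2+\|\tilde\om\Ld^{1/2}f\|^2.
\]
By \eqref{reg1}, the last two terms are $\les A^Cr^{-4/5}(\|\om f\|^2+\|\om h\|^2)$. Take $r$ to be a large multiple of a power of $A$, and let $r'\to\infty$. With \eqref{reg1}, this yields
\begin{align}
\|f\|_{L^2(\jb x)}+[f]_{\jb x^{1/2}}\les A^C\|h\|_{L^2(\jb x)}.
\label{decay}
\end{align}

\smallskip\noindent
$\bullet$ {\bf Step 2: dependence on the data.} Take two smooth data $\Xi$ and $\Xi'$, and $h,h'$ in the unit ball of $L^2(\jb x)$. Let $g=R_\Xi(\bar z)h$, $f=R_{\Xi'}(z)h'$, and $v=u'-u$. Then
\[
\jb{h,(R_\Xi(z)-R_{\Xi'}(z))h'}=\jb{g,(v+c'-c)f}.
\]
Write $\approx$ for equality up to $O((A+A')^C\|\Xi-\Xi'\|)$. We use (P1) and (P4), then insert $f=f^\sharp-f\prec\ta'$ and $g=g^\sharp-g\prec\ta$ and use (P2) and (P3). By \eqref{decay}, we get
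\[
\jb{g,vf}\approx\int\bar g\,(f\circ v)+\int f\,(\bar g\circ v)\approx-\int\bar gf\,(\ta'\circ v+\bar\ta\circ v).
\]
Moreover,
\[
\ta'\circ v+\bar\ta\circ v-(c'-c)=Z'-Z+(\bar\ta\circ v-\ta_v\circ u).
\]
Up to low frequencies, $u=D\ta-D\bar\ta$, and likewise for $v$. So, up to smooth terms, the last bracket equals
\[
D(\bar\ta\circ\ta_v)-\bar\ta\circ D\bar\ta_v-\ta_v\circ D\ta.
\]
By (P2), this is $O(A\|\Xi-\Xi'\|)$ in $\C^{-3\eps}(\jb x^{-2\eps})$. Hence $\jb{h,(R_\Xi(z)-R_{\Xi'}(z))h'}\approx0$.

\smallskip\noindent
$\bullet$ {\bf Step 3: the limit.} By Step 2, the resolvent extends to a weakly continuous function $R_\Xi(z)$ on $\X$. It is strongly continuous, because \eqref{decay} confines $R_\Xi(z)h$ to a compact subset of $L^2$ when $h\in L^2(\jb x)$ and $A$ is bounded. The limit satisfies the resolvent identity and $R_\Xi(z)^*=R_\Xi(\bar z)$.

Let $\Xi_k\to\Xi$ be smooth data, and suppose that $f_k=R_{\Xi_k}(z)h\to0$. By \eqref{reg2} and \eqref{Nest}, $(u_k+c_k)f_k\to0$ in $H^{-1}(\jb x^{-1})$. Testing $(H+u_k+c_k-z)f_k=h$ against $\D$ gives $h=0$. So $R_\Xi(z)$ is injective, and it is the resolvent of a self-adjoint operator.

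The relations \eqref{comm} and \eqref{reg1} pass to the limit, and $L_\Xi f-Hf$ is given by the right-hand side of \eqref{prod}. The same expansion of $(S_Ju+\tilde c_J)f$, together with \eqref{Z}, gives \eqref{Lu}.
\end{proof}

\subsection{Rigidity}

\begin{lemma}\label{LEM:nonzero}
Let $\Xi\in\X$ and $0\le\Im x_*\le\frac12$. Then $f(x_*)\ne0$ for some $f\in\dom L_\Xi$.
\end{lemma}

\begin{proof}
Let $\Xi_k\to\Xi$ be smooth data and $\psi_k=e^{-x^2-\ta_k}$. All bounds below are uniform in $k$ and hold with every weight. Since $\ta_k$ has positive frequencies, $|\ta_k(x+iy)|\les\jb x^\eps$ for $0\le y\le2$. Thus $|\psi_k(x_*)|\gtrsim1$, the functions $\Ld\psi_k$ are bounded in the Schwartz class, and $\psi_k$ is bounded in $H^{2/5}$. From $D\psi_k=(2ix-\Pi u_k)\psi_k$, we get
\[
D\psi_k^\sharp=2ix\psi_k-\Pi u_k\prec\psi_k-\Pi u_k\circ\psi_k+D\psi_k\prec\ta_k.
\]
As $(1-\Pi)\psi_k$ is smooth, this is bounded in $H^{-1/9}$ by (P1) and (P2). By \eqref{Lf} and \eqref{Nest}, $h_k=(L_{\Xi_k}-i)\psi_k$ is bounded in $H^{-1}$ and $\Pi h_k$ is bounded in $H^{-1/9}$. Therefore $\|(1-S_J)h_k\|_{1/4,\jb x}\to0$ as $J\to\infty$, uniformly in $k$.

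By duality, \eqref{reg1} gives $\|R_{\Xi_k}(i)h\|\les\|h\|_{1/4,\jb x}$. A second application of \eqref{reg1} gives $|(R_{\Xi_k}(i)h)(x_*)|\les\|h\|_{1/4,\jb x}$. Since $\psi_k=R_{\Xi_k}(i)h_k$, there is a $J$ such that $|(R_{\Xi_k}(i)S_Jh_k)(x_*)|\gtrsim1$. A subsequence of $S_Jh_k$ converges in $L^2$ to some $h$, and we take $f=R_\Xi(i)h$.
\end{proof}

\begin{proposition}\label{PROP:rigid}
Let $u,u'\in\Sigma$. If a unitary operator $W$ commutes with $X$ and satisfies $WL_uW^*=L_{u'}$, then $W$ is a constant and $u=u'$.
\end{proposition}

\begin{proof}
The operator $W$ is multiplication by a unimodular function $m$, and it maps $\dom L_u$ onto $\dom L_{u'}$. The quotient $Wf/f$ extends $m$ meromorphically to the strip, independently of $f$. By Lemma \ref{LEM:nonzero} for $u$ and $u'$, this extension is continuous and nonzero on $0\le\Im x\le\frac12$. Comparing \eqref{comm} for $L_u$ and $L_{u'}$ gives $|m(a+\frac i2)|=1$ for all $a\in\R$. Thus $\log|m|$ is harmonic and vanishes on both boundary lines, so that
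\[
\log|m(x+iy)|=\sum_{k\ge1}\big(a_ke^{2\pi kx}+b_ke^{-2\pi kx}\big)\sin(2\pi ky).
\]

If $g\not\equiv0$ is holomorphic and of polynomial growth on $0<y<\frac45$, then
\[
\iint_{0<y<\frac12}\big|\log|g(x+iy)|\big|\,e^{-\frac{3\pi}2|x|}dxdy<\infty.
\]
To see this, divide by a power of $x+iy+i$ and map the strip onto the disc. There, the circular means of $|\log|g||$ are bounded, so $|\log|g||(1-r)^{-4/5}$ is integrable. Applying this to $f$ and $Wf$, we see that all $a_k$ and $b_k$ vanish. Hence $m$ is constant and $L_u=L_{u'}$.

Let $v=u'-u$. Fix a point, and choose $f\in\dom L_u$ that does not vanish on a compact interval $I$ around it. By \eqref{reg1} for $u$ and $u'$, we have $f\prec\ta_v\in H^{7/8}(\jb x^{-1})$. By (P5), $\|\Delta_j\ta_v\|_{L^2(I)}\les2^{-3j/4}$. Since $v-2\Re D\ta_v$ is smooth, it follows that $S_Jv\to v$ in $H^{-1/3}_{\rm loc}$ inside $I$. Multiplication by $f^{\pm1}\in\C^{3/8}$ is continuous on this space, and $(S_Jv)f\to0$ by \eqref{Lu}. So $v=0$ inside $I$.
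\end{proof}

Lemma \ref{LEM:noise} and Propositions \ref{PROP:op} and \ref{PROP:rigid} prove Theorem \ref{THM:1}\,(i).

\section{Commuting flows}\label{SEC:flow}

\subsection{The explicit evolution}
Let $\W$ be the real vector space of functions
\[
w(\ld)=-2\pi\varphi(\ld)+i\beta\ld+\gamma,
\]
where $\beta,\gamma\in\R$ and $\varphi$ is a real linear combination of the $\varphi_n$. Such a $\varphi$ is a linear combination of functions $(\ld-z)^{-1}$, $z\notin\R$, and is $O(|\ld|^{-3})$ at infinity.

For self-adjoint $L$, the operator $m=e^{w(L)}$ is bounded and invertible. Hence $E^w=me^{2\pi X}m^*$ is self-adjoint, positive, and injective. Set
\[
F_a^w=(1+e^{-2\pi a}E^w)^{-1}=(m^*)^{-1}\big((m^*m)^{-1}+e^{2\pi(X-a)}\big)^{-1}m^{-1}.
\]
This is strongly continuous under strong resolvent convergence of $L$. It tends strongly to $0$ as $a\to-\infty$ and to $1$ as $a\to\infty$.

With $Y=\varphi(L)$ and $G$ bounded and self-adjoint, define the form
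\[
\J^w(L,G)=2\pi(YG+GY-2GYG)+i\beta[L,G]-2\gamma G(1-G)
\]
on $\dom L$. It is linear in $w$. Differentiating the formula for $F_a^w$, we get
\begin{align}
\frac d{d\tau}F_a^{v+\tau w}=\J^w(L,F_a^{v+\tau w}),\qquad v,w\in\W.
\label{Ric}
\end{align}

The next lemma is the infinitesimal form of \eqref{proj}.

\begin{lemma}\label{LEM:Lax}
Let $\Xi$ be smooth data, $L=L_\Xi$, $w=-2\pi\varphi$, and $Y=\varphi(L)$. Then $\rho(x)=Y(x,x)$ is $C^1$, and
\begin{align}
\rho'(x)=2\Im(\Ld Y)(x,x).
\label{rho}
\end{align}
There is a bounded self-adjoint operator $B$, depending continuously on the coefficients of $u$, such that
\[
i[B,L]=-4\pi\rho'\qquad\text{and}\qquad i[F_a,B]=\J^w(L,F_a)\quad\text{for all }a\in\R.
\]
\end{lemma}

\begin{proof}
Write $Y=R^2KR^*$, where $R=R(i)$ and $K$ is a bounded function of $L$. Since $u$ preserves $\dom H$, the operators $R$, $DR^2$, and $\Ld R^2$ map $L^2$ to $H^1$. So $Y$, $DY$, and $\Ld Y$ have bounded H\"older continuous kernels, and \eqref{rho} is the diagonal of $[L,Y]=0$.

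Let $Y_r=e^{irX}Ye^{-irX}$ and
\[
B=2\,\mathrm{p.v.}\!\int_\R\frac{Y_r}{1-e^{-r}}dr=2\int_0^\infty Y_r\,dr+2\int_0^\infty\frac{Y_r-Y_{-r}}{e^r-1}dr.
\]
By Plancherel's identity in $r$, we have $\int\|R^*e^{-irX}g\|^2dr\les\|g\|^2$. So the first integral on the right defines a bounded operator, and $\int_\R Y_r\,dr=2\pi\rho$ weakly. Next,
\[
e^{irX}Le^{-irX}=L-r+(e^r-1)\Ld.
\]
The resolvent identity then gives $\|Y_r-Y\|\les|r|$, so the second integral converges in norm.

As $Y_r$ commutes with $e^{irX}Le^{-irX}$, we have $[D+u,Y_r]=-e^r[\Ld,Y_r]$ as forms on $\D$. Hence $[L,Y_r]=(1-e^{-r})[D+u,Y_r]$, and
\[
[L,B]=2[D+u,2\pi\rho]=-4\pi i\rho'.
\]

Finally, $\mathrm{p.v.}\int e^{irx}(1-e^{-r})^{-1}dr=\pi\delta_0(x)+i\pi\,\mathrm{p.v.}\coth(\pi x)$. So the kernel of $i[F_a,B]$ is
\[
-2\pi\big(F_a(x)-F_a(y)\big)\coth(\pi(x-y))Y(x,y)=2\pi\big(F_a(x)+F_a(y)-2F_a(x)F_a(y)\big)Y(x,y).\qedhere
\]
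\end{proof}

\subsection{Finite-dimensional approximation}
Fix $w=-2\pi\varphi$. Let $V_N$ be the space of real $\ell$-periodic functions with frequencies $|\xi|\le N$, with the inner product of $L^2(0,\ell)$. Consider
\begin{align}
\dt u=-4\pi\PP_N\rho',\qquad u|_{t=0}=\zeta_N,
\label{Gal}
\end{align}
where $\rho$ is the diagonal of $\varphi(L)$ and $L=H+u+c_N$.

The derivative of $\rho$ with respect to $u$ is a linear combination of operators with kernels $R(z)(x,y)R(z)(y,x)$. These are symmetric, so $\PP_N\rho$ is the gradient of a translation invariant function on $V_N$. Thus \eqref{Gal} is divergence-free and conserves $\int_0^\ell u^2dx$. It is therefore globally well-posed and preserves the law of $\zeta_N$.

\begin{lemma}\label{LEM:err}
Let $u=\zeta_N$. For fixed $z\notin\R$, we have $\E\|R(z)\big((1-\PP_N)\rho'\big)R(z)\|\les N^{-1/15}$.
\end{lemma}

\begin{proof}
We write $\lessapprox$ for bounds that hold up to a random factor whose moments are $O((\log N)^C)$. Let $S$ be a smooth cutoff to frequencies $|\xi|\le N^{1/2}$. Set $u_1=\PP_{N-2N^{1/2}}u$ and $u_2=u-u_1$. Gaussian bounds give
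\[
\|u\|_{L^\infty}\lessapprox N^{1/2},\qquad\|u_2\|_{L^\infty}\lessapprox N^{1/4}.
\]
Let $\|h\|\le1$, $g=R(i)h$, and $f=R(i)g$. By the periodic case of Lemma \ref{LEM:reg}, $f$ and $g$ are $\lessapprox1$ in $\C^{3/8}\cap H^{2/5}$, and $\|\Ld^{1/2}f\|_{H^2}\lessapprox1$. In particular, $(1-S)f$ and $(1-S)g$ are $\lessapprox N^{-3/16}$ in $L^\infty$.

The equation for $f$ gives $\Ld f=k_1+k_2$, where
\begin{align*}
k_1&=-(1-\Pi)(u_1Sf),\\
k_2&=\Pi\Ld f+(1-\Pi)\big(g+(1+i-c_N-D)f-u(1-S)f-u_2Sf\big).
\end{align*}
The function $k_1$ has frequencies $|\xi|\le N-N^{1/2}$. Estimating in the algebra $\C^\eps$, on which $\Pi$ is bounded, we get
\[
\|k_1\|_{L^\infty}\lessapprox N^{\frac12+2\eps},\qquad\|k_2\|_{L^\infty}\lessapprox N^{\frac5{16}+2\eps}.
\]

All these functions depend linearly on $h$. So the same bounds hold for the rows of the corresponding kernels, viewed as $L^2$-valued functions of $x$. Recall that $Y=R^2KR^*$. Then $(\Ld Y)(x,x)$ is the inner product of the row of $g$ with the row of $\Ld f$, the latter composed with $K$. The part coming from $Sg$ and $k_1$ has frequencies $|\xi|\le N$. The rest is $\ell$-periodic and $\lessapprox N^{\frac5{16}+2\eps}$. On $\ell$-periodic functions, $\PP_N$ has norm $O(\log N)$ in $L^\infty$. By \eqref{rho}, we conclude that $\|(1-\PP_N)\rho'\|_{L^\infty}\lessapprox N^{\frac5{16}+2\eps}$.

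When $(1-\PP_N)\rho'$ is integrated against a product of two functions, one of them must have frequency at least $N/2$. The $H^{2/5}$-bound on the range of the resolvent thus gains a factor $N^{-2/5}$. Since $\frac5{16}+2\eps<\frac13$, the claim follows.
\end{proof}

Let $u(t)$ solve \eqref{Gal}, and let $U_N(t)$ solve $\dt U_N=iB(t)U_N$ with $U_N(0)=1$. Denote the resolvent at time $t$ by $R_t(z)$. By Lemma \ref{LEM:Lax},
\[
\dt\big(U_N^*R_t(z)U_N\big)=-4\pi U_N^*R_t(z)\big((1-\PP_N)\rho'\big)R_t(z)U_N.
\]
Since the law of $u(t)$ does not depend on $t$, Lemma \ref{LEM:err} gives
\begin{align}
\E\sup_{0\le t\le1}\|U_N(t)^*R_t(z)U_N(t)-R_0(z)\|\longrightarrow0
\label{G1}
\end{align}
for each $z\notin\R$.

By Lemma \ref{LEM:Lax} again, $U_N^*F_aU_N$ solves the Riccati equation \eqref{Ric} with $U_N^*Y(t)U_N$ in place of $Y(0)$. By \eqref{G1}, these two coefficients are close in norm. Gronwall's inequality then yields
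\begin{align}
\sup_a\|U_N(1)^*F_aU_N(1)-F_a^w\|\longrightarrow0\quad\text{in probability},
\label{G2}
\end{align}
where $F_a^w$ is built from $H+\zeta_N+c_N$.

\subsection{Invariance in infinite volume}

\begin{lemma}\label{LEM:tight}
Let $(\Xi_k,\Xi_k',U_k)$ be random elements of $\X\times\X\times\U$ such that $\Xi_k$ and $\Xi_k'$ both converge in law to $\Xi(\zeta)$. Suppose that $\|R_{\Xi_k'}(z)U_k-U_kR_{\Xi_k}(z)\|\to0$ in probability for each $z\notin\R$. Suppose also that
\begin{align}
\lim_{a\to\infty}\limsup_{k\to\infty}\E\jb{U_kh,(F_{-a}+1-F_a)U_kh}=0
\label{T}
\end{align}
for each $h\in L^2$, and likewise for $U_k^*$. Then the sequence is tight. Every limit in law has the form $(\Xi(u),\Xi(u'),U)$, where $u$ and $u'$ are white noises and $L_{u'}=UL_uU^*$.
\end{lemma}

\begin{proof}
By Dini's theorem, $-imR_\Xi(im)h\to h$ as $m\to\infty$, uniformly for $\Xi$ in compact sets. So for large $m$ and $k$, the vector $U_kh$ is close to $-imR_{\Xi_k'}(im)U_kh$ with high probability. The latter is bounded in $H^{2/5}_{\rm loc}$ by Proposition \ref{PROP:op}. With \eqref{T} and Rellich's theorem, $U_kh$ is tight in $L^2$. The same holds for $U_k^*h$. Letting $h$ run over a countable dense set gives tightness in $\U$. The last claim follows from Proposition \ref{PROP:op}.
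\end{proof}

We will twice use the following standard facts about Polish spaces. A probability measure on a product that is carried by a Borel graph is the law of $(\zeta,\Psi(\zeta))$ for a Borel map $\Psi$. If $(\zeta,\eta_k)$ converges in law to $(\zeta,\Psi(\zeta))$, then $\eta_k\to\Psi(\zeta)$ in probability. Unitary operators are considered modulo constant phases, which we normalize measurably.

\begin{proposition}\label{PROP:flow}
Let $w\in\W$. For $\mu$-almost every $u$, there are a unique $u'=\Phi^w(u)\in\Sigma$ and a unique $U=U^w(u)\in\U$ such that
\begin{align}
L_{u'}=UL_uU^*\qquad\text{and}\qquad U^*e^{2\pi X}U=e^{w(L_u)}e^{2\pi X}\big(e^{w(L_u)}\big)^*.
\label{flow}
\end{align}
The map $\Phi^w$ preserves $\mu$. Almost everywhere, we have $\Phi^{v+w}=\Phi^w\circ\Phi^v$ and $U^{v+w}=(U^w\circ\Phi^v)U^v$. If $w=-2\pi\varphi$, then the solution of \eqref{Gal} at time $1$ converges to $\Phi^w(\zeta)$ in probability.
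\end{proposition}

\begin{proof}
If $(u_1',U_1)$ and $(u_2',U_2)$ both satisfy \eqref{flow}, then $U_2U_1^*$ commutes with $X$ and intertwines $L_{u_1'}$ and $L_{u_2'}$. Uniqueness thus follows from Proposition \ref{PROP:rigid}.

Let $w=-2\pi\varphi$. We apply Lemma \ref{LEM:tight} to $U_N(1)$ and the enhanced solution of \eqref{Gal} at times $0$ and $1$. The first two hypotheses follow from Lemma \ref{LEM:noise}, the invariance for \eqref{Gal}, and \eqref{G1}. By \eqref{G2} and the continuity of $F_a^w$ in the data, the limit in $k$ in \eqref{T} equals $\E\jb{h,(F_{-a}^w+1-F_a^w)h}$, with $F_a^w$ built from $L_\zeta$. This tends to $0$ as $a\to\infty$. For $U_N(1)^*$, run \eqref{Gal} backward from time $1$.

By \eqref{G2}, every limit satisfies \eqref{flow}, and both $u$ and $u'$ are white noises. Together with uniqueness, this gives the existence and measurability of $\Phi^w$, the invariance of $\mu$, and the convergence in probability.

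For general $w$, compose $U$ on the right with $e^{-i\beta L_u}$ and on the left with the translation $f\mapsto f(\,\cdot-\gamma/\pi)$. The composition laws follow from \eqref{flow} and uniqueness, because $U^*e^{w(L_{u'})}U=e^{w(L_u)}$.
\end{proof}

\section{Convergence to the ILW dynamics}\label{SEC:lim}

\subsection{Convergence of the generators}

\begin{proposition}\label{PROP:gen}
Let $\Xi\in\X$, $L=L_\Xi$, and $f\in\dom L$. For $n\ge2$, we have
\[
\big|\jb{f,\J^{w_n}(L,F)f}-\J_0(L;f)\big|\les A^Cn^{-1/4}\|(L+i)f\|^2.
\]
\end{proposition}

\begin{proof}
By Proposition \ref{PROP:op}, we may assume that $\Xi$ is smooth data. Let $z=\pm in$. Define $e$ by $\widehat e(\xi)=(2\pi)^{-1/2}e^{-\xi/2}$, so that $\jb{e,f}=f(\frac i2)$. The function $e_z^0=(H-z)^{-1}e$ is Schwartz. Set
\[
e_z=R(z)e=e_z^0-R(z)(u+c)e_z^0.
\]

\smallskip\noindent
$\bullet$ {\bf Step 1: asymptotics of $e_z$.} As $\eta\downarrow0$, we have
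\begin{align}
e_z(\tfrac i2-i\eta)=\frac1{2\pi\eta}+M(z)+o(1),
\label{M}
\end{align}
where $M(z)=M_0(z)-\jb{e_{\bar z}^0,(u+c)e_z}$ and
\[
M_0(z)=\frac1{2\pi}\int\Big(\frac{e^{-\xi}}{p(\xi)-z}-\mathbf 1_{\xi<0}\Big)d\xi=-\frac{\log(-z)}{2\pi}+O\Big(\frac{\log n}n\Big).
\]
Since $u+c$ is real, the resolvent identity gives $\Im M(z)=\Im z\,\|e_z\|^2$. Setting $d=|M(z)-M_0(z)|$, we obtain $\|e_z\|^2\les(1+d)/n$.

A direct computation gives $\|e_{\bar z}^0\|_{H^1(\jb x)}\les n^{-1/2}\log n$. Also, $Le_z=e+ze_z$ and $\|e\|_{3/4,\om}\les1$. By \eqref{Nest} and \eqref{reg2},
\[
d\les A^Cn^{-\frac12}\log n\,\big(1+n\|e_z\|\big)^{\frac{24}{35}}\|e_z\|^{\frac{11}{35}}\les A^Cn^{-\frac14}(1+d)^{\frac12}.
\]
Therefore
\begin{align}
\Big|M(z)+\frac{\log(-z)}{2\pi}\Big|+\|e_z\|\les A^Cn^{-1/4}.
\label{M2}
\end{align}

\smallskip\noindent
$\bullet$ {\bf Step 2: two exact identities.} Let $\|(L+i)f\|=1$, and write $\approx$ for equality up to $O(A^Cn^{-1/4})$. Set
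\[
f_0=f(\tfrac i2),\qquad f_1=f'(\tfrac i2),\qquad k=FLf-iF'f.
\]
Then $\|k\|\les1$ and $|f_0|+|f_1|\les A^C$. The identity \eqref{comm} says that
\begin{align}
Ff=R(z)(k-zFf)-if_0e_z,\qquad\text{that is,}\qquad LR(z)Ff=R(z)k-if_0e_z.
\label{I1}
\end{align}
In particular, \eqref{M2} gives
\begin{align}
-zR(z)Ff=Ff-LR(z)Ff\approx Ff\quad\text{in }L^2.
\label{I2}
\end{align}
Now evaluate the first identity in \eqref{I1} at $\frac i2-i\eta$. We have $F(\frac i2-i\eta)=\frac1{2\pi i\eta}+\frac12+O(\eta)$. By \eqref{M} the poles cancel, and the finite parts give
\begin{align}
-z\jb{e_{\bar z},Ff}=\frac{f_0}2-\frac{f_1}{2\pi}+if_0M(z)-\jb{e_{\bar z},k}.
\label{I3}
\end{align}

\smallskip\noindent
$\bullet$ {\bf Step 3: conclusion.} Let
\[
\chi_n(\ld)=\Re\frac{-z\ld}{\ld-z}=\frac{n^2\ld}{\ld^2+n^2}.
\]
By \eqref{I1}, \eqref{I2}, and the conjugate of \eqref{I3} at $\bar z$, we have
\begin{align*}
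\jb{Ff,-zLR(z)Ff}&=\jb{-\bar zR(\bar z)Ff,k}-if_0\jb{Ff,-ze_z}\\
&\approx\jb{Ff,k}-\frac i2|f_0|^2+\frac i{2\pi}f_0\bar f_1-|f_0|^2\overline{M(\bar z)}.
\end{align*}
Taking real parts and using \eqref{M2}, we get
\[
\jb{Ff,\chi_n(L)Ff}\approx\Re\jb{Lf,F^2f}+\frac1{2\pi}\Im(\bar f_0f_1)+\frac{\log n}{2\pi}|f_0|^2.
\]
By \eqref{I2}, we also have $\jb{\chi_n(L)f,Ff}\approx\jb{Lf,Ff}$.

Note that $\varphi_n=\frac43\chi_n-\frac13\chi_{2n}$ and $F'=-2\pi F(1-F)$. With $Y=\varphi_n(L)$, we conclude that
\[
2\pi\jb{f,(YF+FY-2FYF)f}\approx\J_0(L;f)-\beta_n|f_0|^2.
\]
The remaining part of $\J^{w_n}(L,F)$ is $\beta_n(i[L,F]-F')$. By \eqref{comm}, it contributes exactly $\beta_n|f_0|^2$.
\end{proof}

\subsection{Proof of Theorem \ref{THM:1}\,(ii)--(iv)}
For a symmetric form $\J$ on $\dom L_\zeta$, let $\|\J\|_\zeta$ be the supremum of $|\jb{f,\J f}|$ over $\|(L_\zeta+i)f\|\le1$. In this subsection, $F_a^w$ is built from $L_\zeta$.

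\smallskip\noindent
$\bullet$ {\bf Step 1: the Cauchy property.} By Proposition \ref{PROP:flow}, the pair $(L_\zeta,F_a^v)$ is unitarily equivalent to $(L_{\Phi^v(\zeta)},F_a)$. Since $\mu$ is invariant under $\Phi^v$ and under translations, the law of $\|\J^w(L_\zeta,F_a^v)\|_\zeta$ depends neither on $v$ nor on $a$. Integrating \eqref{Ric}, we obtain
\[
\E\|F_a^{v+w}-F_a^v\|_\zeta\le\E\|\J^w(L_\zeta,F)\|_\zeta.
\]
Recall that $\J^w$ is linear in $w$. By Proposition \ref{PROP:gen} and Lemma \ref{LEM:noise},
\begin{align}
\sup_{a\in\R}\E\big\|F_a^{t'w_{n'}}-F_a^{tw_n}\big\|_\zeta\les|t|n^{-1/4}+|t-t'|
\label{Cauchy}
\end{align}
for $n'\ge n$. In particular, the forms $F_a^{tw_n}$ converge to a limit $F_a(t)$, which is a measurable function of $\zeta$.

\smallskip\noindent
$\bullet$ {\bf Step 2: the limiting flow.} Let $t_k\to t$ and $n_k\to\infty$, and set $v_k=t_kw_{n_k}$. We apply Lemma \ref{LEM:tight} to
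\[
\big(\Xi(\zeta),\ \Xi(\Phi^{v_k}(\zeta)),\ U^{v_k}(\zeta)\big).
\]
Only \eqref{T} needs to be checked. Let $\|h\|=1$ and $h_m=-imR(im)h$, so that $\|(L_\zeta+i)h_m\|\les m$. By \eqref{Cauchy},
\[
\limsup_{k\to\infty}\E\jb{h,F_{-a}^{v_k}h}\le\E\jb{h,F_{-a}^{tw_n}h}+C\,\E\|h-h_m\|+Cm^2|t|n^{-1/4}.
\]
Now let $a$, then $n$, and then $m$ tend to infinity. The term $1-F_a^{v_k}$ is handled in the same way. The adjoint of $U^{v_k}(\zeta)$ is $U^{-v_k}(\Phi^{v_k}(\zeta))$, which has the law of $U^{-v_k}(\zeta)$, so the argument also applies to it.

Every limit $(\Xi(\zeta),\Xi(u'),U)$ satisfies
\[
L_{u'}=UL_\zeta U^*\qquad\text{and}\qquad U^*FU=F_0(t).
\]
By Proposition \ref{PROP:rigid}, these relations determine $u'=:\Phi_t(\zeta)$ and $U=:U(t)$. Hence
\begin{align}
\Xi(\Phi^{v_k}(\zeta))\longrightarrow\Xi(\Phi_t(\zeta))\qquad\text{and}\qquad U^{v_k}(\zeta)\longrightarrow U(t)
\label{conv}
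\end{align}
in probability, and $\Phi_t$ preserves $\mu$. This proves \eqref{formula}.

Since $t_k\to t$ was arbitrary, a diagonal argument shows that $\Phi_t(\zeta)$ and $U(t)$ are continuous in probability. We take jointly measurable versions. Composition of measure-preserving maps is continuous for convergence in measure, so the group law passes to the limit.

The solution of \eqref{Gal0} at time $t$ is the solution of \eqref{Gal} with $\varphi=t\varphi_n$ at time $1$, translated by $\beta_nt$. So (iv) follows from Proposition \ref{PROP:flow} and \eqref{conv}. All the random variables involved are tight in $H^s_{\rm loc}$ for every $s<-\frac12$, so the limits hold in these spaces.

\smallskip\noindent
$\bullet$ {\bf Step 3: the equation.} Let $h\in L^2$ and $f=(L_\zeta+i)^{-1}h$. Write $u_n(\tau)=\Phi^{\tau w_n}(\zeta)$ and $U_n(\tau)=U^{\tau w_n}(\zeta)$. By \eqref{Ric} and \eqref{flow},
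\[
\jb{f,(F_a^{tw_n}-F_a)f}=\int_0^t\big\langle U_n(\tau)f,\J^{w_n}(L_{u_n(\tau)},F_a)U_n(\tau)f\big\rangle d\tau.
\]
Each $u_n(\tau)$ is a white noise. By Proposition \ref{PROP:gen} and translation invariance, we may therefore replace the integrand by $\J_a(L_{u_n(\tau)};U_n(\tau)f)$, with an error $O(n^{-1/4})$ in expectation.

We have $U_n(\tau)f=(L_{u_n(\tau)}+i)^{-1}U_n(\tau)h$. By Proposition \ref{PROP:op}, the function $\J_a(L_\Xi;(L_\Xi+i)^{-1}g)$ is continuous in $(\Xi,g)$ and is $O(A^C\|g\|^2)$. By \eqref{conv}, the new integrand thus converges in mean for each $\tau$, with a uniform bound. Letting $n\to\infty$ gives \eqref{sol} for this $f$. Taking $h$ in a countable dense set gives it for all $f\in\dom L_\zeta$. This completes the proof of Theorem \ref{THM:1}.\qed

\subsection{On the approximating equations}
Proposition \ref{PROP:gen} identifies the limit of the generators through the Lax pair. For smooth potentials, one can also see it directly. The following lemma is not used above.

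\begin{lemma}\label{LEM:cons}
Let $u$ be a real trigonometric polynomial, and let $\rho_n$ be the diagonal of $\varphi_n(H+u)$. Then, in the sense of distributions,
\[
-4\pi\dx\rho_n+\beta_n\dx u\longrightarrow\G_{1/2}\dx^2u+\dx(u^2).
\]
\end{lemma}

\begin{proof}
We have $\varphi_n=\frac43\chi_n-\frac13\chi_{2n}$ and $\chi_n(L)=n^2\Re R(z)$ with $z=in$. Expand $R(z)$ in powers of $u$. The term of order $0$ contributes a constant to $\rho_n$. The diagonal of the term of order $k\ge1$ is $O(C^kn^{-k})$, so the orders $k\ge3$ vanish in the limit. The quadratic term has diagonal $u^2/(4\pi z^2)+o(n^{-2})$, which produces $\dx(u^2)$.

The linear term has symbol $-I(\xi)/2\pi$, where
\[
I(\xi)=\int\frac{d\eta}{(p(\eta)-z)(p(\eta+\xi)-z)}=\frac{1-\kappa}\xi\int\frac{e^{-\eta}\,d\eta}{(p(\eta)-z)(p(\eta+\xi)-z)}
\]
and $\kappa=e^{-\xi}$. The second equality follows from $p(\eta+\xi)-p(\eta)=\xi-(1-\kappa)e^{-\eta}$. Substitute $\tau=e^{-\eta}$ and expand to first order in the terms $1+\log\tau$ and $1+\log(\kappa\tau)$ of the denominators. This gives
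\[
I(\xi)=-\frac1z+\frac1{z^2}\bigg(\log(-z)+1+\frac{1-\kappa}\xi\int_0^\infty\frac{(1-\tau)\log\tau}{(1+\tau)^2(1+\kappa\tau)}d\tau\bigg)+o(n^{-2}).
\]
By partial fractions, the last term in the bracket is $-\frac\xi2\coth\frac\xi2$. Hence
\[
2n^2\Re I(\xi)=\xi\coth\tfrac\xi2-2-2\log n+o(1),
\]
and $\xi\coth\frac\xi2-2$ is the symbol of $\G_{1/2}\dx$.
\end{proof}

\end{document}
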